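# Least-energy sign-changing solutions of the scalar field equation exist in every dimension $N\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N\ge2$ and every subcritical $p>1$, we prove that $-\Delta u+u=|u|^{p-1}u$ in $\mathbb R^N$ has a sign-changing solution of least energy. Its energy is less than seven times that of the ground state. The best previous bound was ten times, for $N\ge4$. No symmetry is imposed.

## 1. Introduction

Let $N\ge2$ and $p>1$, with $p<\frac{N+2}{N-2}$ if $N\ge3$. Consider real solutions of
$$-\Delta u+u=f(u):=|u|^{p-1}u,\qquad u\in H^1(\mathbb R^N).\tag{1}$$
They are the critical points of
$$I(u)=\tfrac12\|u\|^2-\int F(u),\qquad F(t)=\frac{|t|^{p+1}}{p+1},$$
where $\|\cdot\|$ is the $H^1$ norm. Let $Q$ be the positive radial ground state, and put
$$c_0=I(Q),\qquad c_{\rm nod}=\inf\{I(u):u\text{ is a sign-changing solution of (1)}\}.$$
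Nonzero solutions of one sign are translates of $\pm Q$. So (1) has a first excited state precisely when $c_{\rm nod}$ is attained.

**Previous results.** Sign-changing solutions exist, both radial [BeL] and nonradial [BW, MPW, AMPW]. Weth [We] proved that $c_{\rm nod}>2c_0$. Clapp and Srikanth [CSr] gave an upper bound, which Clapp and Soares [CSo, Corollary 1.2] improved to
$$c_{\rm nod}<10c_0\qquad(N\ge4).$$
I know of no such bound for $N=2,3$, and of no general result on attainment.

In bounded domains, least-energy sign-changing solutions are found by minimizing on the nodal Nehari set. In $\mathbb R^N$ that infimum is $2c_0$ and is not attained. If one minimizes over solutions instead, the obstacle is that $c_{\rm nod}$ might equal $Kc_0$, with a minimizing sequence splitting into $K$ copies of $\pm Q$. Attraction and repulsion between such bumps can balance, as the solutions in [MPW, AMPW] show.

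**Theorem 1.** *For every $N\ge2$ and every subcritical $p>1$:*

1. *$c_{\rm nod}<7c_0$.*
2. *$c_{\rm nod}$ is attained. Every sequence of sign-changing solutions with $I(u_n)\to c_{\rm nod}$ has a subsequence that converges in $H^1$ after translations.*

The second part follows from the first and the next result.

**Theorem 2.** *Let $2\le K\le6$ and $\sigma_i=\pm1$. There is no sequence of solutions of (1) with*
$$\Big\|u_n-\sum_{i=1}^K\sigma_iQ(\cdot-z_i^n)\Big\|\to0,\qquad \min_{i\ne j}|z_i^n-z_j^n|\to\infty .$$

**Method.** The starting point is Ishizuka's paper [I] on the damped Klein–Gordon equation, for $N=2$ and $p>2$. For a regular hexagon of bumps around a bump of the opposite sign, the leading interactions cancel. Ishizuka shows that the next terms are attractive, controlling the three-body terms by a Fermat-point inequality. He also passes to limiting balance equations on a contact graph.

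We extend both ideas to all $N$ and $p$. The hexagon estimate keeps a large family of seven-bump functions strictly below $7c_0$. An argument in the spirit of Bahri and Coron [BaC], using a mod 5 Euler class, turns this into a solution. The balance equations have no solution with fewer than seven points in any dimension, and this gives compactness.

## 2. Standard facts

Write $|\cdot|_s$ for the $L^s$ norm. Let $\mathcal N=\{u\ne0:\|u\|^2=|u|_{p+1}^{p+1}\}$, and let $\pi:H^1\setminus\{0\}\to\mathcal N$ be the radial projection. Put
$$J(u)=I(\pi u)=\max_{t\ge0}I(tu)=c_p\Big(\frac{\|u\|}{|u|_{p+1}}\Big)^{\frac{2(p+1)}{p-1}},\qquad c_p=\tfrac12-\tfrac1{p+1}.$$
The map $I''$ is uniformly continuous on bounded sets. Orthogonality always refers to $H^1$.

**Ground state** [GNN, K, CGNT]. We have $c_0=\min_{\mathcal N}I$. The kernel of $I''(Q)$ is spanned by the $\partial_kQ$, and $I''(Q)$ is coercive on $\{Q,\partial_1Q,\dots,\partial_NQ\}^\perp$. Writing $Q(x)=q(|x|)$, we have
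$$q(r),\ -q'(r),\ q''(r)=(c_Q+o(1))\,r^{-\frac{N-1}2}e^{-r},\qquad c_Q>0.$$
In particular $|\nabla Q|+|D^2Q|\lesssim Q\lesssim e^{-|x|}$ and $Q(x-y)\lesssim Q(y)(1+|x|)^{\frac{N-1}2}e^{|x|}$. Put $\kappa=\int Q^pe^{x_1}$ and $\Psi(r)=\int Q^p\,Q(\cdot-re_1)$. Dominated convergence gives
$$\Psi(r),\ -\Psi'(r),\ \Psi''(r)=(\kappa+o(1))\,q(r).\tag{2}$$

**Splitting** [BeC], [Wi, Chapter 8]. Suppose that $I(u_n)\to c>0$ and $I'(u_n)\to0$. Then, along a subsequence,
$$u_n=\sum_{i=1}^Kw_i(\cdot-z_i^n)+o(1)\ \text{ in }H^1,\qquad c=\sum_{i=1}^K I(w_i),\tag{3}$$
where the $w_i$ are nonzero solutions and $|z_i^n-z_j^n|\to\infty$ for $i\ne j$. This also applies to Palais–Smale sequences of $I|_{\mathcal N}$.

**Sums of bumps.** For a fixed number of centres $z_i$ with signs $\sigma_i$, write
$$U_i=\sigma_iQ(\cdot-z_i),\quad S_z=\sum_iU_i,\quad r_{ij}=|z_i-z_j|,\quad D=D(z)=\min_{i\ne j}r_{ij}.$$
Let $H_z$ be the orthogonal complement of all the $U_i$ and $\partial_kU_i$. The following lemma is standard; compare [BaC, BaL].

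**Lemma 3.**

(a) *For large $D$, $\|I''(S_z)v\|\gtrsim\|v\|$ if $v$ is orthogonal to all $\partial_kU_i$, and $I''(S_z)[v,v]\gtrsim\|v\|^2$ if $v\in H_z$.*

(b) *If $u_n-S_{z^n}\to0$ and $D(z^n)\to\infty$, the centres can be changed by $o(1)$ so that $u_n-S_{z^n}$ is orthogonal to all $\partial_kU_i$.*

(c) *Take $\sigma_0=1$ and $\sigma_1=\dots=\sigma_5=-1$. For $a\in\mathbb R^5$ put $S_{z,a}=U_0+\sum_{j=1}^5e^{a_j}U_j$. For small $\delta_0>0$, consider*
$$(z,a,v)\mapsto\pi(S_{z,a}+v),\qquad D(z)>\delta_0^{-1},\ \ |a|<\delta_0,\ \ v\in H_z,\ \ \|v\|<\delta_0 .$$
*Modulo permutations of $1,\dots,5$, this is a homeomorphism onto an open subset of $\mathcal N$.*

*Proof.* For (a), take $D(z^n)\to\infty$ and unit vectors $v_n$ with the stated orthogonality. Along a subsequence, $v_n(\cdot+z_i^n)\rightharpoonup V_i$, with
$$\sum\|V_i\|^2\le1,\qquad \int f'(S_{z^n})v_n^2\to\sum\int f'(Q)V_i^2 .$$
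If $I''(S_{z^n})v_n\to0$, each $V_i$ both belongs to and is orthogonal to $\ker I''(Q)$. The limit above is then zero, a contradiction. If $v_n\in H_{z^n}$, the limit is at most $1-c$ by the coercivity of $I''(Q)$.

The functions $U_i,\partial_kU_i$ are asymptotically orthogonal. So the implicit function theorem solves the orthogonality conditions uniquely, in neighbourhoods of uniform size, for the centres or for the centres and amplitudes. This gives (b) and the local statement in (c). As $\delta_0\to0$, two representations of one function have $o(1)$-close parameters after relabelling. By local uniqueness they coincide. ∎

## 3. Interaction estimates

At a point $x$, let $m_1\ge m_2\ge m_3$ be the three largest of the numbers $|U_i(x)|$, with $m_3=0$ if there are two bumps. Let $d_1\le d_2\le d_3$ be the distances from $x$ to the corresponding centres.

Since $d_1+d_2\ge D$, for $s\ge0$, $t>0$ and $D\ge1$ we have
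$$\int m_1^sm_2^t\lesssim D^N\exp\Big(-\min\Big\{t,\frac{s+t}2\Big\}D\Big).\tag{4}$$
Indeed, the integrand is bounded by a multiple of the stated exponential, and $\{d_1\le D\}$ has volume $O(D^N)$. Outside that set, use the bound $Ce^{-(s+t)d_1}$.

Fix $\beta$ with $\frac12<\beta<\frac12\min\{p,2\}$. We have $|f(S_z)-\sum f(U_i)|\lesssim m_1^{p-1}m_2$. Estimating its $L^2$ norm by (4), and its product with $U_i$ by (2), gives
$$\|I'(S_z)\|\lesssim e^{-\beta D},\qquad |I'(S_z)U_i|\lesssim e^{-D}.\tag{5}$$

Define the pair energies $E_\pm(r)=I(Q\pm Q(\cdot-re_1))-2c_0$ and the exponents
$$(\lambda,\gamma)=\begin{cases}\big(\frac{p+1}2,\ 1+(p-1)(\sqrt3-1)\big),&p\le2,\\[2pt] \big(\sqrt3,\ \sqrt3+(2-\sqrt3)\min\{p-2,1\}\big),&p>2.\end{cases}$$
In both cases $1<\lambda<\gamma\le2$.

**Lemma 4.**

(a) *$E_\pm(r)=\mp(\kappa+o(1))q(r)$. For large $r$, $E_+$ is negative, increasing and concave.*

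(b) *For large $R$,*
$$6E_+(R)+6E_-(R)+E_+(\sqrt3R)\le-cR^{-C}e^{-\lambda R}.$$

(c) *For $K$ bumps,*
$$I(S_z)=Kc_0+\sum_{i<j}E_{\sigma_i\sigma_j}(r_{ij})+O(D^Ne^{-\gamma D}).$$

*Proof.* Put $a=Q$ and $b=Q(\cdot-re_1)$. Then
$$E_+=\Psi-\int[F(a+b)-F(a)-F(b)].$$
Translation invariance gives $\frac d{dr}\int F(a+b)=\int f(a+b)\partial_1a$. Also
$$\Psi''=-\int f'(a)\partial_1a\,\partial_1b=-\int f'(b)\partial_1a\,\partial_1b .$$
Hence
$$E_+''=-\Psi''+\int[f'(a+b)-f'(a)-f'(b)]\,\partial_1a\,\partial_1b .$$
The bracket is $O(m_2^{\min\{p-1,1\}})$, so the integral is $o(q(r))$ by (4). Thus $E_+''=-(\kappa+o(1))q$. Since $E_+\to0$, concavity gives $E_+'\to0$. Integrating twice proves the assertions about $E_+$.

Next,
$$E_++E_-=-\int[F(a+b)+F(a-b)-2F(a)-2F(b)].$$
The integrand is $O(m_1^{p-1}m_2^2)$, so the integral is $o(q(r))$. This completes (a).

The integrand is also positive, because $p+1>2$ gives
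$$F(a+b)+F(a-b)\ge2F\big(\sqrt{a^2+b^2}\big)>2F(a)+2F(b).$$
On the unit ball about $re_1/2$, both $a$ and $b$ are comparable to $q(r/2)$. By homogeneity, $E_++E_-\le-cq(r/2)^{p+1}$. Together with $E_+(\sqrt3R)\le-cq(\sqrt3R)$, this proves (b).

In (c) the quadratic part of $I$ is exactly pairwise. The error is therefore $-\int T$, where
$$T=F\Big(\sum U_i\Big)-\sum F(U_i)-\sum_{i<j}[F(U_i+U_j)-F(U_i)-F(U_j)].$$
At a given point, relabel so that $|U_1|=m_1$, and put $h(t)=F(U_1+t)-F(U_1)$. Then
$$T=h\Big(\sum_{j\ge2}U_j\Big)-\sum_{j\ge2}h(U_j)-\sum_{2\le i<j}[F(U_i+U_j)-F(U_i)-F(U_j)].$$
We have $h(0)=F(0)=0$ and $|h''|+|F''|\lesssim m_1^{p-1}$ on the relevant interval. Therefore
$$|T|\lesssim m_1^{p-1}m_2m_3\lesssim e^{-[(p-1)d_1+d_2+d_3]}.$$
We claim that
$$d_2+d_3\ge D,\qquad d_1+d_2+d_3\ge\sqrt3D,\qquad 2d_1+d_2+d_3\ge2D.$$
The first and third follow from the triangle inequality. For the second, as in [I], minimize the sum of the distances to the three centres. If the minimum is at a centre, it is at least $2D$. Otherwise the three segments meet at angles of $120^\circ$, and their lengths $l_1\le l_2\le l_3$ satisfy
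$$D^2\le l_1^2+l_1l_2+l_2^2\le\tfrac13(l_1+2l_2)^2\le\tfrac13(l_1+l_2+l_3)^2 .$$
Convex combinations of the three inequalities give $(p-1)d_1+d_2+d_3\ge\gamma D$. Now integrate as in (4). ∎

## 4. Six or fewer bumps cannot balance

**Lemma 5.** *Let $K\le6$ and $y_1,\dots,y_K\in\mathbb R^N$, with $|y_i-y_j|\ge1$ for $i\neq j$. Let $w_{ij}=w_{ji}$ be real numbers that vanish unless $|y_i-y_j|=1$. If*
$$\sum_{j\ne i}w_{ij}(y_j-y_i)=0\quad\text{for every }i,$$
*then all $w_{ij}$ vanish.*

The centred regular hexagon shows that this fails for $K=7$.

*Proof.* Suppose otherwise. Call $i,j$ neighbours if $w_{ij}\ne0$, and discard the points with no neighbour. Let $d$ be the dimension of the affine span of the remaining points.

*Case $d\le2$.* At a vertex of the convex hull, the unit vectors to the neighbours lie in a cone of angle less than $180^\circ$. They are linearly dependent, so there are at least three of them. This excludes $d=1$.

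Their mutual angles are at least $60^\circ$, so every interior angle of the hull is at least $120^\circ$. Since $K\le6$, the points are the vertices of a hexagon with all angles $120^\circ$, and each side joins neighbours. This is the regular unit hexagon, in which no vertex has a third point at distance one. This is a contradiction.

*Case $d\ge3$.* Define a symmetric matrix by $\Omega_{ij}=w_{ij}$ for $i\ne j$ and $\Omega_{ii}=-\sum_{j\ne i}w_{ij}$. Its kernel contains the constant vector and the coordinate vectors of $y$. So its rank $r$ satisfies $1\le r\le K-1-d\le2$.

Write $\Omega_{ij}=B(g_i,g_j)$, where $B$ is a nondegenerate symmetric form on $\mathbb R^r$ and the vectors $g_i$ span $\mathbb R^r$. Each $g_i$ is nonzero, and
$$\sum_jg_j=0,\qquad\sum_jg_j\otimes y_j=0.\tag{6}$$
By (6), the vector $v=\sum_j(1-|y_i-y_j|^2)g_j$ does not depend on $i$. For $i\neq j$ put $c_{ij}=|y_i-y_j|^2-1\ge0$. Then $c_{ij}B(g_i,g_j)=0$, so
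$$v=g_i-\sum_{j\ne i}c_{ij}g_j,\qquad B(g_i,v)=B(g_i,g_i).\tag{7}$$

Suppose that some $g_i$ is non-isotropic, that is, $B(g_i,g_i)\ne0$. By (7), $g_i$ is the $B$-orthogonal projection of $v$ onto $\mathbb Rg_i$. If $c_{ij}>0$, then $r=2$ and $g_j$ spans $g_i^\perp$. So $g_j$ is also non-isotropic, and it is the complementary projection $v-g_i$. Thus (7) gives
$$\Big(1+\sum_{j\ne i}c_{ij}\Big)(v-g_i)=0.$$
Hence every non-isotropic $g_i$ equals $v$. An isotropic $g_j$ would satisfy $B(g_j,v)=0$, forcing $v\in g_j^\perp=\mathbb Rg_j$ to be isotropic. Therefore all $g_j$ equal $v\ne0$, contradicting (6).

So every $g_i$ is isotropic. Then $r=2$, and the two isotropic lines divide the points into two nonempty classes. The relations (6) hold in each class separately, so each class is affinely dependent. Points in different classes have $B(g_i,g_j)\ne0$, hence distance one. Each class therefore lies on a sphere. Three or fewer distinct points on a sphere are affinely independent. It follows that $K\ge8$, a contradiction. ∎

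**Proof of Theorem 2.** Suppose that such a sequence exists, and omit the index $n$. By Lemma 3(b), write $u=S_z+\phi$ with $\phi\to0$ orthogonal to all $\partial_kU_i$. We have
$$0=I'(S_z)+I''(S_z)\phi+o(\|\phi\|).$$
Lemma 3(a) and (5) give $\|\phi\|\lesssim e^{-\beta D}$.

Test (1) with $\nabla U_i$. Since $(-\Delta+1)\nabla U_i=f'(U_i)\nabla U_i$ and $\int f(U_i)\nabla U_i=0$, we obtain
$$\int G_i\nabla U_i=0,\qquad G_i=f(u)-f(U_i)-f'(U_i)(u-U_i).$$
We claim that
$$\Big|G_i-\sum_{j\ne i}f(U_j)\Big||U_i|\lesssim m_1^{p-1}m_2^2+m_1m_2^p+m_2(|\phi|+|\phi|^p)+\phi^2+|\phi|^{p+1}.\tag{8}$$
Where $|U_i|=m_1$, use $|u-U_i|\lesssim m_2+|\phi|$ and the elementary bound
$$|G_i|\lesssim|U_i|^{p-2}|u-U_i|^2+\mathbf 1_{p>2}|u-U_i|^p .$$
Where $|U_j|=m_1$ for some $j\ne i$, use $|U_i|\le m_2$ and
$$|f(u)-f(U_j)|\lesssim m_1^{p-1}(m_2+|\phi|)+|\phi|^p,\qquad |f'(U_i)(u-U_i)|\lesssim m_2^{p-1}(m_1+|\phi|).$$
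In both cases the remaining terms $f(U_l)$ are $O(m_2^p)$. This proves (8).

By (4), Hölder's inequality and $\beta>\frac12$, the right side of (8) has integral $o(q(D))$. Hence $\sum_{j\ne i}\int f(U_j)\nabla U_i=o(q(D))$. By (2), this says
$$\sum_{j\ne i}\sigma_i\sigma_j\frac{q(r_{ij})}{q(D)}\,\frac{z_j-z_i}{r_{ij}}\to0 .$$

Along a subsequence, $\sigma_i\sigma_jq(r_{ij})/q(D)\to w_{ij}$. Some $w_{i_0j_0}$ equals $\pm1$, and $w_{ij}\ne0$ implies $r_{ij}/D\to1$. Consider the connected component of $i_0$ in the graph $\{w_{ij}\neq0\}$. On it, the points $(z_i-z_{i_0})/D$ converge along a further subsequence. Their limits contradict Lemma 5. ∎

## 5. A family of functions below $7c_0$

Let $\mathcal B_k$ be the space of probability measures on $S^1$ with at most $k$ atoms, with the weak topology. By Carathéodory's theorem on trigonometric moments [GS, Chapter 4], the first $k$ Fourier coefficients map $\mathcal B_k$ bijectively onto the boundary of a convex body in $\mathbb C^k$. Thus
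$$\mathcal B_k\cong S^{2k-1}.$$

Let $Y=[0,1]\times\{b\in\mathbb R^{N-2}:|b|\le1\}$, a topological ball of dimension $N-1$. For $N=2$ there is no variable $b$. Put
$$P_k=Y\times\mathcal B_k,\qquad\partial P_k=\partial Y\times\mathcal B_k .$$
For $\xi\in S^1$ let $x(b,\xi)=(\sqrt{1-|b|^2}\,\xi,\,b)\in S^{N-1}$. For large $R$, define the continuous map $h_R:P_6\to\mathcal N$ by
$$h_R(\theta,b,\mu)=\pi\Big((1-\theta)Q-\theta\int Q(\cdot-Rx(b,\xi))\,d\mu(\xi)\Big).$$
The function in parentheses has $L^{p+1}$ norm bounded away from zero, uniformly for large $R$.

**Proposition 6.** *We have*
$$\limsup_{R\to\infty}\ \max_{P_5\cup\partial P_6}I\circ h_R\le6c_0,\qquad\text{and}\qquad \max_{P_6}I\circ h_R<7c_0\ \text{ for all large }R .$$

*Proof.* Write $\mu=\sum t_j\delta_{\xi_j}$ and $z_j=Rx(b,\xi_j)$. Put $Q_j=Q(\cdot-z_j)$, $W=\sum t_jQ_j$ and $Q_*=\max_jQ_j$. Then
$$\|W\|^2=\int W\sum t_jQ_j^p\le\int W^2Q_*^{p-1}\le|W|_{p+1}^2|Q_*|_{p+1}^{p-1}.$$
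So $J(W)\le c_p\int Q_*^{p+1}$, which is at most $c_0$ times the number of distinct $z_j$. The interaction between $Q$ and $W$ tends to zero uniformly. Therefore
$$I(h_R)\le c_0+c_p\int Q_*^{p+1}+o(1).\tag{9}$$
This proves the first assertion on $P_5$ and where $|b|=1$. For $\theta=0$ the energy is $c_0$, and for $\theta=1$ it is $J(W)\le6c_0$.

Now suppose that $I(h_R)\ge7c_0$ at some parameters, along a sequence $R\to\infty$. By (9), there are six points $z_j$ and their mutual distances tend to infinity. Add $z_0=0$, with $\sigma_0=1$ and all other signs negative. Then $D\to\infty$ and $D\le R$.

Let $\psi(\alpha)=I(\sum_{i=0}^6\alpha_iU_i)$ on $[0,\infty)^7$. This function is negative outside a fixed bounded set. It converges in $C^2_{\rm loc}$ to $\sum I(\alpha_iQ)$, whose unique maximum, at $\mathbf 1=(1,\dots,1)$, is nondegenerate. By (5),
$$7c_0\le\max\psi\le\psi(\mathbf 1)+C|\nabla\psi(\mathbf 1)|^2\le I(S_z)+Ce^{-2D}.$$
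Lemma 4(c) yields
$$0\le6E_-(R)+\sum_{1\le i<j\le6}E_+(r_{ij})+CD^Ne^{-\gamma D}.\tag{10}$$
Every $E_+$ term is negative. If $D<R$, one of them is $E_+(D)$, so Lemma 4(a) gives $q(D)\lesssim q(R)$. In all cases $D=R-O(1)$.

The six points lie on a circle of radius at most $R$. Label them in cyclic order. The inscribed hexagon has perimeter at most $6R$. Since $E_+$ is concave and increasing, its six sides contribute at most $6E_+(R)$ to (10). Also, two of $z_1,z_3,z_5$ are at distance at most $\sqrt3R$. Hence
$$0\le6E_-(R)+6E_+(R)+E_+(\sqrt3R)+CR^Ne^{-\gamma R}.$$
This contradicts Lemma 4(b), because $\lambda<\gamma$. ∎

## 6. A cohomology class on well-separated configurations

Cohomology has coefficients in $\mathbb F_5$ unless indicated. Let $\mathcal F$ be the space of ordered $5$-tuples of distinct points of $S^{N-1}$, and put
$$\rho(x)=\max_{i\ne j}x_i\cdot x_j,\qquad M=(\mathcal F\times\mathbb R^5)/\mathfrak S_5 .$$
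The symmetric group permutes the indices in both factors. The action is free, so $M$ is a manifold of dimension $5N$. Write its points as $[x,a]$.

Let $x_j''\in\mathbb R^{N-2}$ denote the last $N-2$ coordinates of $x_j$, and set
$$L=\{[x,a]\in M:x_1''=\dots=x_5''\},\qquad \ell=N+8=\dim P_5 .$$

We use the following theorem of F. Cohen [Co], in the form proved in [BLZ, Section 6]. Here $\operatorname{Conf}_5(\mathbb R^d)$ is the ordered configuration space.

> For $d\ge2$, the classifying homomorphism $H^k(B\mathbb Z_5)\to H^k(\operatorname{Conf}_5(\mathbb R^d)/\mathbb Z_5)$ is injective for $k\le4(d-1)$.

**Proposition 7.** *$L$ is an $\ell$-dimensional submanifold, closed as a subset of $M$. For every $\varepsilon>0$ there are a compact set*
$$A\subset\{[x,a]:\rho(x)\le\tfrac13,\ |a|\le\varepsilon\}$$
*and a class $\chi\in H^\ell(M,M\setminus A)$ whose image in $H^\ell_c(L)$ is nonzero.*

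*Proof. Step 1: a compactly supported class.* Let $V=\{t\in\mathbb R^5:\sum t_j=0\}$, and let $\zeta$ be the vector bundle over $M$ associated with the representation $V^{\oplus(N-2)}$. Then $L$ is the zero set of the section
$$\Big(x_j''-\tfrac15\sum_ix_i''\Big)_{j=1}^5 .$$
On $L$ we have $|x_j''|<1$, since the points are distinct. The projection $x_j\mapsto x_j''$ is a submersion there. So the section is transverse to zero, and $\dim L=5N-4(N-2)=\ell$.

A transposition acts by $(-1)^N$ on the orientations of both $\mathcal F\times\mathbb R^5$ and $V^{\oplus(N-2)}$. Hence $M$ and $\zeta$ have the same orientation system $\mathcal O$, and $L$ is orientable. The Poincaré dual of $L$ is the mod 5 Euler class
$$e(\zeta)\in H^{4(N-2)}(M;\mathcal O).$$

This class is nonzero. For $N=2$ it is $1$. For $N\ge3$, use an embedding $\mathbb R^{N-1}\subset S^{N-1}$ and $a=0$ to pull it back to $\operatorname{Conf}_5(\mathbb R^{N-1})/\mathbb Z_5$. As a representation of $\mathbb Z_5$, $V$ is the sum of the complex characters of weights $1$ and $2$. The pullback is therefore the image of $\pm(2\tau^2)^{N-2}$, where $\tau\in H^2(B\mathbb Z_5)$ is the polynomial generator. It is nonzero by Cohen's theorem with $d=N-1$.

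By Poincaré duality there is $\chi\in H^\ell_c(M)$ with
$$\langle\chi|_L,[L]\rangle=\pm\langle\chi\smile e(\zeta),[M]\rangle\ne0 .$$

*Step 2: five points can be pushed apart.* We use the stress criterion for hard spheres; compare [BBK, KKLS]. We claim that if $\rho=\rho(x)\ge\frac13$, some tangent vector at $x$ gives a negative derivative to every $x_i\cdot x_j$ that equals $\rho$.

Otherwise, by the separation theorem, there are symmetric weights $w_{ij}\ge0$, not all zero and supported on those pairs, such that
$$\sum_jw_{ij}(x_j-\rho x_i)=0\quad\text{for every } i.$$
Restrict to a nontrivial connected component of the weighted graph, and let $d$ be the dimension of the linear span of its points. Since $0<\rho<1$, we have $d\ge2$.

The stochastic matrix $(w_{ij}/\sum_kw_{ik})$ has size at most five and trace zero. It is similar to a symmetric matrix, and its eigenvalues lie in $[-1,1]$. They include $1$, and they include $\rho$ with multiplicity at least $d$. If $d\ge3$, the trace is at least $1+3\rho-1>0$, which is impossible.

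If $d=2$, the points lie on a great circle, and each has a neighbour on both sides at angle $\arccos\rho$. This requires $5\arccos\rho\ge2\pi$. That is impossible because $\rho\ge\frac13>\cos\frac{2\pi}5$. The claim follows.

*Step 3: moving the support.* The class $\chi$ is supported in a set $\{\rho\le\rho_1,\ |a|\le C\}$ with $\frac13\le\rho_1<1$. By Step 2, a partition of unity and averaging give a smooth, compactly supported, $\mathfrak S_5$-invariant vector field on $\mathcal F$ with the following property: on the compact set $\{\frac13\le\rho\le\rho_1\}$, each maximal inner product has derivative at most $-1$.

Its time-one map sends $\{\rho\le\rho_1\}$ into $\{\rho\le\frac13\}$. Combine it with a linear contraction in $a$. The resulting homeomorphism of $M$ is properly isotopic to the identity, so it acts trivially on $H_c^\ell(M)$. It moves the support of $\chi$ into the required set. ∎

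## 7. Proof of Theorem 1(1)

Assume that no sign-changing solution has energy below $7c_0$. By (3),
$$I|_{\mathcal N}\text{ has no Palais–Smale sequence at any level in }(6c_0,7c_0).\tag{11}$$

We use the coordinates of Lemma 3(c). For $0<\delta<\delta_0$ and $R_0>\delta_0^{-1}$, let $\mathcal U\subset\mathcal N$ be the open set given by
$$D(z)>R_0,\qquad |a|<\delta,\qquad\|v\|<\delta .$$
Associate to $z$ the five directions $x_j=(z_j-z_0)/|z_j-z_0|$.

Let $P^\circ=\operatorname{int}Y\times(\mathcal B_5\setminus\mathcal B_4)$. It is a connected open subset of the interior of $P_5$. There is a homeomorphism $\iota:P^\circ\to L$ given by
$$\iota\Big(\theta,b,\sum t_j\delta_{\xi_j}\Big)=[x,a],\qquad x_j=x(b,\xi_j),\qquad e^{a_j}=\frac{\theta t_j}{1-\theta}.\tag{12}$$

**Step 1: coordinates of the test functions.** The following holds if $\delta$ is small and $R_0$ is large.

*If $R\ge R_0$, $y\in P_5\cup\partial P_6$ and $h_R(y)\in\mathcal U$, then $y\in P^\circ$. The coordinates of $h_R(y)$ are $z_0=0$, $z_j=Rx_j$, $a$, and $v=0$, with $x,a$ as in (12).*

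To see this, take any sequence of such data with $\delta\to0$ and $R_0\to\infty$. Then $h_R(y)-S_z\to0$ with $D(z)\to\infty$. In particular $h_R(y)$ changes sign, so $0<\theta<1$. It is therefore a combination, with bounded coefficients, of at most six translates of $Q$.

After translation by each of the six mutually diverging $z_i$, its weak limit is $\sigma_iQ$. So exactly one of its centres stays at bounded distance from each $z_i$, and the corresponding coefficient tends to $\sigma_i$. Thus, eventually, $y\in P^\circ$ and the parameters listed above belong to the domain in Lemma 3(c). Uniqueness of coordinates proves the assertion.

**Step 2: an energy barrier.** Suppose that $\rho(x)\le\frac13$. For $1\le i<j\le5$,
$$r_{ij}^2\ge r_{0i}^2+r_{0j}^2-\tfrac23r_{0i}r_{0j}\ge\tfrac43r_{0i}r_{0j}.$$
Hence $D=\min_jr_{0j}$, and bumps of equal sign are at distance at least $2D/\sqrt3$. Lemma 4 gives $I(S_z)\ge6c_0+\frac\kappa2q(D)$ for large $D$.

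For small $v\in H_z$, Lemma 3(a) and (5) give
$$I(S_z+v)\ge I(S_z)-Ce^{-\beta D}\|v\|+c\|v\|^2 .$$
Recall that $e^{-2\beta D}=o(q(D))$ and $J\ge I$. After decreasing $\delta$ and increasing $R_0$, we obtain
$$J(S_{z,a}+v)\ge6c_0+c_1q(D)+c_1\|v\|^2-C_1|a|\tag{13}$$
whenever $\rho(x)\le\frac13$, $D\ge R_0$, $|a|\le\delta$ and $\|v\|\le\delta$.

Fix these $\delta$ and $R_0$, and set
$$\eta=\tfrac13\min\{c_1q(R_0),\,c_1\delta^2,\,c_0\},\qquad\varepsilon=\min\{\delta/2,\ \eta/C_1\},$$
$$X=\{u\in\mathcal N:I(u)\le6c_0+\eta\}.$$
Take $A$ and $\chi$ from Proposition 7 for this $\varepsilon$.

**Step 3: a class on $X$.** Let $\mathcal V$ consist of the points of $X\cap\mathcal U$ whose five directions are distinct. It is open in $X$. Define the continuous map $\Phi:\mathcal V\to M$ by $\Phi(u)=[x,a]$, and put $\Sigma=\Phi^{-1}(A)$.

The set $\Sigma$ is closed in $X$. Indeed, let $u_n\in\Sigma$ converge to $u\in X$. Each $u_n$ has $L^2$ mass bounded below near each of its centres, so the centres are bounded. Along a subsequence, the coordinates converge to coordinates $(z,a,v)$ of $u$ with
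$$[x,a]\in A,\qquad D\ge R_0,\qquad\|v\|\le\delta .$$
If $D=R_0$ or $\|v\|=\delta$, then (13) gives $I(u)\ge6c_0+2\eta$, which is false. Hence $u\in\Sigma$.

By excision, $\Phi^*\chi\in H^\ell(\mathcal V,\mathcal V\setminus\Sigma)$ defines a class
$$\omega\in H^\ell(X,X\setminus\Sigma).$$

**Step 4: the class is nonzero on $P_5$.** By Proposition 6, choose $R>R_0$ such that
$$I\circ h_R<6c_0+\eta/2\ \text{ on }P_5\cup\partial P_6,\qquad\max_{P_6}I\circ h_R<7c_0 .$$
By Step 1, $h_R(\partial P_6)$ misses $\Sigma$, and $P_5\cap h_R^{-1}(\Sigma)\subset\iota^{-1}(A)$.

Conversely, near the compact set $\iota^{-1}(A)\subset P^\circ$ we have $\rho(x)<\frac12$ and $|a|<\delta$. There $D=R>R_0$, so $h_R$ takes values in $\mathcal V$ and $\Phi\circ h_R=\iota$.

It follows that $(h_R|_{P_5})^*\omega\in H^\ell(P_5,\partial P_5)$ is the image of the nonzero class $\iota^*(\chi|_L)$ under the natural map
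$$H^\ell_c(P^\circ)\to H^\ell(P_5,\partial P_5).$$
This map is an isomorphism, since $P^\circ$ is a connected open subset of the interior of the compact, connected, orientable $\ell$-manifold $P_5\cong Y\times S^9$. Therefore
$$(h_R|_{P_5})^*\omega\ne0.\tag{14}$$

**Step 5: contradiction.** By (11), the gradient of $I|_{\mathcal N}$ is bounded away from zero on $I^{-1}([s,t])$ for every $[s,t]\subset(6c_0,7c_0)$. A truncated gradient flow therefore deforms $h_R$ into a continuous map
$$g:P_6\to X,\qquad g=h_R\ \text{ on }P_5\cup\partial P_6 .$$
Since $Y$ is a ball of dimension $N-1$ and $\mathcal B_6\cong S^{11}$,
$$g^*\omega\in H^{N+8}(P_6,\partial P_6)\cong H^9(S^{11})=0 .$$
Restricting to $(P_5,\partial P_5)$ contradicts (14). Hence $c_{\rm nod}<7c_0$. ∎

## 8. Proof of Theorem 1(2)

Let $u_n$ be sign-changing solutions with $I(u_n)\to c_{\rm nod}$, and apply (3).

Suppose that every profile $w_i$ has one sign. Then the profiles are translates of $\pm Q$, and $Kc_0=c_{\rm nod}<7c_0$, so $K\le6$. Theorem 2 excludes $2\le K\le6$. The case $K=1$ is also impossible: the positive and negative parts of $u_n$ both belong to $\mathcal N$, so their $L^{p+1}$ norms are bounded away from zero.

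Thus some profile changes sign, and its energy is at least $c_{\rm nod}$. All profiles have positive energy, so it is the only profile and its energy equals $c_{\rm nod}$. By (3), a subsequence of $u_n$ converges to it in $H^1$ after translations. ∎
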